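\documentclass{amsart}
\usepackage{amssymb,array}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\title[Signatures on Highest Weight Modules]{Signatures on Irreducible Highest Weight Modules by Elementary Positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kazhdan-Lusztig polynomials count the composition factors of Verma modules, and Yee showed that a signed variant of them governs the signature of the invariant Hermitian form on an irreducible highest weight module. Her recursion for the signed polynomials was derived from the Jantzen conjecture. We give a short proof of the recursion and of the signature formula which needs only translation functors, a determinant formula of Jantzen, and one lemma about symmetric forms over $\bbR[[t]]$. The Kazhdan-Lusztig multiplicity formula and the semisimplicity of the Jantzen layers are not assumed: they come out of the same induction. We also correct the recursion for non-integral weights and for non-dominant deformation directions.
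\end{abstract}
\maketitle

\section{Introduction}

\subsection{Signatures and Unitarity}
An irreducible representation is unitary when it carries a definite invariant Hermitian form. It is usually easy to decide whether some invariant form exists, so the classification of the unitary representations of a real reductive group turns on the computation of signatures. Highest weight modules are a natural place to begin, because Zuckerman functors build Harish-Chandra modules from them and signatures can be followed through this construction \cite{W}.

Yee computed the signatures of irreducible Verma modules in \cite{Y05}. In \cite{Y08} she expressed the signature of an irreducible highest weight module in terms of these. The coefficients come from signed Kazhdan-Lusztig polynomials, for which she gave recursive formulas. Our purpose is to prove these results by elementary means.

\subsection{Overview}
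Let $\g_0$ be a real semisimple Lie algebra with a compact Cartan subalgebra $\h_0$, and let $\g\supset\h$ be the complexifications. An irreducible highest weight module which has regular infinitesimal character and admits an invariant Hermitian form is of the form $L(x\lambda)$. Here $\lambda$ is regular, antidominant and imaginary on $\h_0$, and $x$ lies in the integral Weyl group $W_\lambda$. The signed Kazhdan-Lusztig polynomial $S^\delta_{x,y}$ records the signs with which $L(y\lambda)$ occurs in the Jantzen layers of $M(x\lambda)$, deformed in the direction $\delta$. For dominant $\delta$ we prove that
$$S^\delta_{x,y}(q)=g(x,y)\,P_{w_\lambda x,w_\lambda y}(-q)$$
with an explicit sign $g(x,y)$. We also obtain Yee's signature formula (Theorem \ref{chain}) and her recursion (Theorem \ref{main}).

The recursion as printed in \cite[Theorem 4.6.10]{Y08} has to be amended. Yee corrected one sign in \cite{Y14}, and a further sign is needed when $\lambda$ is not integral (Example 1). Moreover, the recursion is asserted for $\delta$ in any Weyl chamber, and in that generality its rules contradict one another (Example 2). The recursion proved here computes the polynomials for dominant $\delta$, and their values at $q=1$ for every regular $\delta$. The signature formula involves only these values, so we obtain it for every chamber.

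Like Yee, we follow the induction of Gabber and Joseph \cite{GJ}. Wall crossing produces a module $Y$ with a deformed Verma submodule $X$ and a deformed Verma quotient $Z$. The task is to find the Jantzen layers of $X$ from those of $Y$ and $Z$, and at this point Gabber and Joseph needed the Jantzen conjecture. We include in the induction hypothesis the statement that the forms on the multiplicity spaces of the layers are definite, with alternating signs. Lemma \ref{key}, which is linear algebra, shows that this property passes to $X$ and determines the multiplicities as well. The only results we quote in the proof are textbook facts about category $\cO$, a formula from \cite{J74}, and the combinatorial identities of \cite{KL}.

Section \ref{forms} sets up forms, layers and multiplicity spaces. Section \ref{polys} defines the signed polynomials, derives the signature formula, and discusses earlier work. Section \ref{rec} contains the lemma, the induction and the recursive formulas. Section \ref{examples} gives the two examples.

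\section{Forms on Verma Modules and Their Layers}\label{forms}

\subsection{Contravariant and Invariant Forms}
Fix positive roots $\Delta^+$ with half sum $\rho$, and let $\Lambda\supset\Lambda_r$ be the weight and root lattices. The weights which are imaginary on $\h_0$ make up the real span $\h^*_\bbR$ of the roots. Let $M(\mu)$ be the Verma module of highest weight $\mu-\rho$, and let $L(\mu)$ be its simple quotient.

Throughout, $\lambda\in\h^*_\bbR$ is regular and antidominant, so that $(\lambda,\beta^\vee)\notin\bbZ_{\ge0}$ for $\beta\in\Delta^+$. Let $\Delta_\lambda$ be its system of integral roots, with Weyl group $W_\lambda$. The letters $x,y,z$ denote elements of $W_\lambda$. Simple reflections, the length $\ell$, the Bruhat order and the long element $w_\lambda$ all refer to $\Delta_\lambda\cap\Delta^+$. Weights are ordered in the usual way, so $xs>x$ implies $xs\lambda>x\lambda$.

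Let $\varepsilon:\Lambda_r\to\bbZ/2$ be the homomorphism which is $0$ on compact roots and $1$ on non-compact roots. We may choose Chevalley generators $X_\alpha,Y_\alpha$ whose conjugates with respect to $\g_0$ satisfy $-\bar X_\alpha=(-1)^{\varepsilon(\alpha)}Y_\alpha$. Let $U$ be the enveloping algebra of the real Lie algebra they generate, and let $\sigma$ be the anti-automorphism of $U$ which exchanges $X_\alpha$ and $Y_\alpha$. We work with real $U$-modules.

A {\bf form} on a module will mean a symmetric bilinear form with $\ip{uv}{v'}=\ip{v}{\sigma(u)v'}$ for $u\in U$. A highest weight module has a unique form for which its generator has norm $1$. This form is non-degenerate on $L(\mu)$, and positive definite if $L(\mu)$ is finite-dimensional. We write $N\{c\}$ for $N$ with its form multiplied by $c$.

Let $\sig$ denote the number of positive squares of a form minus the number of negative ones. Let $\sch N$ be the formal character whose coefficients are the values of $\sig$ on the weight spaces of $N$. On the weight space of $M(\mu)$ of weight $\mu-\rho-\gamma$, the $\g_0$-invariant Hermitian form is $(-1)^{\varepsilon(\gamma)}$ times the sesquilinear extension of our form. Its {\bf signature character} $ch_s$ is therefore obtained from $\sch$ by inserting these signs. The same holds for $L(\mu)$ and for the Jantzen layers of $M(\mu)$.

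\subsection{Lattices and the Jantzen Filtration}
Let $A=\bbR[[t]]$ and $K=\bbR((t))$. Write $[c]_j$ for the coefficient of $t^j$ in $c\in K$, and order $K$ by the sign of the lowest non-zero coefficient. Define a homomorphism $\omega:K^\times\to\bbZ/4$ by
$$\omega(c)=\val c\quad\text{if }c>0,\qquad \omega(c)=\val c+2\quad\text{if }c<0.$$

A {\bf lattice} is a free $A$-module $V$ of finite rank with an $A$-valued symmetric form which is non-degenerate on $V_K=V\otimes_AK$. Put
$$V^j=\{v\in V:\ip vV\subset t^jA\},$$
and let $\bar V^j$ be the image of $V^j$ in $\bar V=V/tV$. The $j$th {\bf layer} is $V_j=\bar V^j/\bar V^{j+1}$, with the form induced by $[\ip\cdot\cdot]_j$.

Every lattice has an orthogonal basis whose vectors have norms $\pm t^b$. We call $b$ the {\bf level} of the basis vector. The basis vectors of level at least $j$ span $\bar V^j$, and those of level $j$ give a basis of $V_j$. Hence the layers are non-degenerate, and
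\begin{equation}\label{sums}
\val\det V=\sum_{j\ge1}\dim\bar V^j,\qquad \sig V_K=\sum_{j\ge0}\sig V_j .
\end{equation}

The following terminology keeps track of all our signs. A real vector space with a form has {\bf type} $m\in\bbZ/4$ if it is positive definite and $m=0$, or negative definite and $m=2$. The zero space has every type, and it is the only space of odd type. A lattice $V$ has {\bf type} $k$ if each $V_j$ has type $k-j$. Equivalently, $\omega$ takes the value $k$ on the norm of each vector of an orthogonal basis. Multiplying the form by $c$ adds $\omega(c)$ to the type.

Call $\delta\in\h^*_\bbR$ {\bf regular} if $(\delta,\beta^\vee)\ne0$ for all $\beta\in\Delta_\lambda$, and {\bf dominant} if $(\delta,\beta^\vee)>0$ for all $\beta\in\Delta_\lambda\cap\Delta^+$. Fix a regular $\delta$. For $\mu\in\lambda+\Lambda$, let $M(\mu)_A$ be the Verma module over $A$ of highest weight $\mu+t\delta-\rho$. No coroot takes an integer value on $\mu+t\delta$, so this module is simple over $K$ and its weight spaces are lattices. Their layers assemble into the {\bf Jantzen layers} $M(\mu)_j$. These are modules in category $\cO$ with non-degenerate forms, and $M(\mu)_0=L(\mu)$.

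Suppose that commuting self-adjoint operators act on a lattice $V$ and have real eigenvalues on $\bar V$. By Hensel's lemma, the generalized eigenspace decomposition of $\bar V$ lifts to $V$, with projectors which are polynomials in the operators. The lifted decomposition is thus orthogonal, is compatible with layers, and is respected by all maps commuting with the operators. In particular, $\sigma$ fixes the centre of $U$, so deformed modules split orthogonally according to their central characters modulo $t$.

\subsection{Multiplicity Spaces}
Let $\cO_\lambda$ consist of the modules in $\cO$ whose composition factors are among the $L(z\lambda)$. Fix $y$. By the density theorem, some $u_y\in U$ acts on the weight space of weight $y\lambda-\rho$ of $L(z\lambda)$ by $1$ if $z=y$, and by $0$ for all $z\neq y$. Taking the component of weight zero and averaging it with its image under $\sigma$, we may suppose that $u_y$ has weight zero and that $\sigma(u_y)=u_y$.

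For $N\in\cO_\lambda$, let $N[y]$ be the generalized $1$-eigenspace of $u_y$ in the weight space of weight $y\lambda-\rho$. The functor $N\mapsto N[y]$ is exact. The space $L(z\lambda)[y]$ is the highest weight line if $z=y$, and zero otherwise. Hence
$$\dim N[y]=[N:L(y\lambda)].$$
If $N$ has a form, then $N[y]$ is an orthogonal summand of the weight space. By the preceding paragraph the construction also applies to deformed modules, where it gives an exact functor with $N[y]_j=N_j[y]$.

For $\nu\in\h^*_\bbR$, put
$$n(\nu)=\#\{\beta\in\Delta^+:(\nu,\beta^\vee)>0\}.$$
For $c\in\bbR^\times$, we say that $L(\nu)\{c\}$ has {\bf type} $n(\nu)+\omega(c)\in\bbZ/4$. A module has {\bf type} $k$ if it is an orthogonal direct sum of simple modules of type $k$.

\begin{lemma}\label{types}
Let $N\in\cO$ have a non-degenerate form.
\begin{itemize}
\item[i)] $N$ has type $k$ if and only if the restriction of the form to each simple submodule is non-zero and of type $k$.
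\item[ii)] Let $N\in\cO_\lambda$. If $N$ has type $k$, then $N[y]$ has type $k-n(y\lambda)$. If $N[y]$ has type $k-n(y\lambda)$, then each submodule isomorphic to $L(y\lambda)$ has type $k$.
\end{itemize}
\end{lemma}
\begin{proof}
A simple submodule on which the form is non-zero splits off orthogonally. This gives ``if'' in i), by induction on length. Conversely, let $N$ have type $k$. The highest weight vector of a simple submodule lies in the span of the highest weight vectors of the summands isomorphic to it. The form is definite on this span, with the required sign. Part ii) holds because $L(z\lambda)[y]$ is the highest weight line or zero.
\end{proof}

\begin{lemma}\label{witt}
Let $N\in\cO_\lambda$ have a non-degenerate form. Let $\Phi$ be the identity functor, or a composite of tensor products with finite-dimensional simple modules and projections onto central characters. Then
$$\sch\Phi N=\sum_z\sig N[z]\cdot\sch\Phi L(z\lambda).$$
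\end{lemma}
\begin{proof}
We use induction on length. Let $L\subset N$ be simple. If the form is non-zero on $L$, then $N=L\oplus L^\perp$, and both sides are additive. Otherwise $L$ is isotropic. Then $\Phi L$ and $L[z]$ are isotropic, with orthogonal complements $\Phi(L^\perp)$ and $L^\perp[z]$. So neither side changes when $N$ is replaced by $L^\perp/L$.
\end{proof}

\section{Classical and Signed Kazhdan-Lusztig Polynomials}\label{polys}

\subsection{The Classical Polynomials}
Let $P_{x,y}$ be the Kazhdan-Lusztig polynomials of $W_\lambda$, and put $Q_{x,y}=P_{w_\lambda x,w_\lambda y}$. Then $Q_{x,x}=1$, and $Q_{x,y}=0$ unless $y\le x$. Let $\mu_{z,y}$ be the coefficient of $q^{(\ell(z)-\ell(y)-1)/2}$ in $Q_{z,y}$. For a simple reflection $s$, formulas (2.2.c) and (2.3.g) of \cite{KL} give:
\begin{itemize}
\item[a)] $Q_{xs,y}=Q_{x,y}$ if $xs>x$ and $ys>y$.
\item[a$'$)] $Q_{sx,y}=Q_{x,y}$ if $sx>x$ and $sy>y$.
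\item[b)] If $xs>x$ and $ys<y$, then
$$Q_{xs,y}+qQ_{x,y}=Q_{x,ys}+\sum_{z<zs}\mu_{z,y}\,q^{(\ell(z)-\ell(y)+1)/2}Q_{x,z}.$$
\end{itemize}
By \cite[Theorem 3.1]{KL}, the inverse of the matrix $(Q_{x,y})$ has $(x,y)$ entry $(-1)^{\ell(x)-\ell(y)}P_{y,x}$.

\subsection{The Signed Polynomials and a Formula for $ch_sL(x\lambda)$}
Lemma \ref{witt} with $\Phi$ the identity shows that
\begin{equation}\label{adef}
ch_sM(x\lambda)_j=\sum_ya^\delta_{x,y,j}\,ch_sL(y\lambda),\qquad
a^\delta_{x,y,j}=(-1)^{\varepsilon(x\lambda-y\lambda)}\sig M(x\lambda)_j[y].
\end{equation}
The {\bf signed Kazhdan-Lusztig polynomials} are
$$S^\delta_{x,y}(q)=\sum_{j\ge0}a^\delta_{x,y,j}\,q^{(\ell(x)-\ell(y)-j)/2},$$
regarded for now as Laurent polynomials in $q^{1/2}$. In \cite{Y08} they are written $P^{\lambda,w}_{w_\lambda x,w_\lambda y}$, where $w$ labels the chamber of $\delta$ and $w=w_\lambda$ is the dominant chamber. We have $S^\delta_{x,x}=1$. Also $S^\delta_{x,y}=0$ unless $y\le x$, since only then can $L(y\lambda)$ occur in $M(x\lambda)$ \cite[Chapter 5]{H}.

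Let $R^\delta(\mu)=e^{-t\delta}ch_sM(\mu+t\delta)$ for small real $t>0$. Up to the shift, this is the signature character of an irreducible Verma module. It is computed in \cite{Y05}, and as in \cite{Y08} we express our answer in terms of it.

\begin{theorem}\label{chain}
For every regular $\delta$,
$$ch_sL(x\lambda)=\sum_{y_1<\dots<y_r=x}(-1)^{r-1}\Big(\prod_{i=2}^rS^\delta_{y_i,y_{i-1}}(1)\Big)R^\delta(y_1\lambda).$$
\end{theorem}
\begin{proof}
The Gram matrices of the weight spaces are polynomial in $t$, so their signatures for small $t>0$ are their signatures over $K$. By (\ref{sums}) and (\ref{adef}),
\begin{equation}\label{RS}
R^\delta(x\lambda)=\sum_{y\le x}S^\delta_{x,y}(1)\,ch_sL(y\lambda).
\end{equation}
Invert this unitriangular system by the geometric series.
\end{proof}

\begin{remark}
In \cite[Theorem 3.2.3]{Y08} this formula is stated for maximally compact Cartan subalgebras, with all the $y_i\lambda$ imaginary. The same proof applies. One argues as in Lemma \ref{witt} directly with Hermitian forms, noting that a simple submodule of non-imaginary highest weight is isotropic. The substance lies in computing the coefficients, which is done in \cite{Y08}, as here, for compact Cartan subalgebras.
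\end{remark}

\subsection{Earlier Work}
The Kazhdan-Lusztig conjecture was proved by Beilinson and Bernstein \cite{BB81} and by Brylinski and Kashiwara \cite{BK}. Gabber and Joseph \cite{GJ} showed that the Jantzen conjecture implies that the Jantzen layers are semisimple, with multiplicities given by the coefficients of $Q_{x,y}$. Beilinson and Bernstein \cite{BB93} then proved the Jantzen conjecture geometrically.

The use of Jantzen layers to follow signatures is due to Vogan \cite{V}. Yee \cite{Y08} added signs to the argument of Gabber and Joseph by means of Jantzen's determinant formula, taking the Jantzen conjecture as known. She deduced from her recursion the relation with $Q_{x,y}(-q)$ in \cite{Y14}, and gave a closed inversion formula in \cite{Y12}. The analogous relation for Harish-Chandra modules is due to Adams, van Leeuwen, Trapa and Vogan \cite[Theorem 20.6]{ALTV}. Their orientation numbers are the model for the integers $o(x)$ below. Davis and Vilonen \cite{DV} gave another proof of their theorem using mixed Hodge modules.

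The principle that non-degeneracy is best proved by carrying definiteness through an induction comes from de Cataldo and Migliorini \cite{dCM} and from Elias and Williamson \cite{EW}. Building on \cite{EW}, Williamson \cite{Wi} proved local Hodge-Riemann relations for Soergel bimodules and, through work of Soergel and K\"ubel, obtained the Jantzen conjecture algebraically. Our lattices of type $k$ have the sign pattern of these relations. He also showed that the Jantzen filtration can depend on a non-dominant regular direction. This is why our polynomials are indexed by $\delta$ and not by its chamber.

The new ingredient here is Lemma \ref{key}, which we have not found in the literature. It allows the induction of \cite{GJ} to run without the Jantzen conjecture and without any Lefschetz theorem.

\section{Recursive Formulas for the Signed Polynomials}\label{rec}

\subsection{A Lemma on Lattices}

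\begin{lemma}\label{key}
Let $Y$ be a lattice, let $Y_K=X_K\oplus Z_K$ be an orthogonal decomposition, and let $\pi$ be the projection onto $Z_K$. Put $X=Y\cap X_K$ and $Z=\pi(Y)$. Assume that the form is $A$-valued on $Z$ and that $tZ\subset Y$. Assume also that
\begin{itemize}
\item[i)] $Z$ has type $k$,
\item[ii)] $X_0$ has type $k$, and
\item[iii)] $Y_j$ has type $k-j$ for every $j\ge1$.
\end{itemize}
Then $X$ and $Y$ have type $k$, and $\dim Y_j=\dim X_j+\dim Z_j$ for all $j\geq0$.
\end{lemma}

\begin{proof}
Put $e_j=(-1)^{(k-j)/2}$ if $k-j$ is even, and $e_j=0$ otherwise. Thus $e_{j+2}=-e_j$. A layer $V_j$ has type $k-j$ exactly when $[\ip vv]_j\in e_j\bbR_{\ge0}$ for all $v\in V^j$. Choose an orthogonal basis $f_i$ of $Z$ with $\ip{f_i}{f_i}=e_{b_i}t^{b_i}$.

\smallskip
{\it Step 1: for each $u\in X^j$ there is $f\in Z_K$ such that $u+f\in Y^j$ and $[\ip ff]_j\in-e_j\bbR_{\ge0}$.}

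Since $Y/X\cong Z$ is free, the functional $\ip u\cdot:X\to t^jA$ extends to a functional $Y\to t^jA$. The extension is represented by a vector $u+f$ with $f\in Z_K$. Pairing with $tf_i\in Y$ shows that the coefficient of $f_i$ in $f$ lies in $t^{j-b_i-1}A$. We are free to change this coefficient by an element of $t^{j-b_i}A$, because $\ip{f_i}Y=t^{b_i}A$. So we may suppose that
$$f=\sum_ir_i\,t^{j-b_i-1}f_i\qquad\text{with }r_i\in\bbR.$$
If $f=0$ we are done. Otherwise let $b$ be the largest $b_i$ with $r_i\ne0$.

Suppose that $b\ge j-1$. The vector
$$w=t^{b-j+2}(u+f)=t^{b-j+2}u+\sum_ir_i\,t^{b-b_i+1}f_i$$
lies in $X+tZ\subset Y$ and pairs with $Y$ into $t^{b+2}A$. Thus $w\in Y^{b+2}$. The norm of $t^{b-j+2}u$ has valuation at least $2b-j+4\ge b+3$, so
$$[\ip ww]_{b+2}=e_b\sum_{b_i=b}r_i^2 .$$
This is non-zero and has sign $e_b=-e_{b+2}$, contrary to iii).

Therefore $b\le j-2$. It follows that $f\in tZ\subset Y$, so $u+f\in Y^j$. Finally, $[\ip ff]_j=e_{j-2}\sum_{b_i=j-2}r_i^2$, which lies in $-e_j\bbR_{\ge0}$.

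\smallskip
{\it Step 2: $X$ has type $k$.}
Let $j\ge1$ and $u\in X^j$, and take $f$ as in Step 1. By iii),
$$[\ip uu]_j=[\ip{u+f}{u+f}]_j-[\ip ff]_j\in e_j\bbR_{\ge0}.$$
The case $j=0$ is ii).

\smallskip
{\it Step 3: the dimensions add.}
The sequence $0\to\bar X\to\bar Y\to\bar Z\to0$ is exact. Let $j\ge1$ with $k-j$ even. If $w\in Y^j$, then $t\ip{\pi w}Z=\ip w{tZ}\subset t^jA$, so $\pi w\in Z^{j-1}$. As $Z_{j-1}=0$, we see that $\pi$ maps $\bar Y^j$ into $\bar Z^j$.

An element of the kernel is represented by some $v\in X$ of the form $v=w+tw'$, with $w\in Y^j$ and $w'\in Y$. Let $u$ be a vector of level $i<j$ in an orthogonal basis of $X$, and take $u+f\in Y^i$ as in Step 1. Then
$$\ip vu=\ip v{u+f}=\ip w{u+f}+t\ip{w'}{u+f}\in t^{i+1}A,$$
so the coefficient of $u$ in $v$ is divisible by $t$. Hence the kernel lies in $\bar X^j$, and
$$\dim\bar Y^j\le\dim\bar X^j+\dim\bar Z^j .$$
If $j\ge1$ and $k-j$ is odd, then $X_j=Y_j=Z_j=0$, and this inequality follows from the one for $j+1$.

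A basis of $X$ together with lifts of the $f_i$ is a basis of $Y$. Replacing the lifts by the $f_i$ is a unipotent change of basis over $K$, so $\val\det Y=\val\det X+\val\det Z$. By (\ref{sums}), all our inequalities are therefore equalities. Equality is clear for $j=0$. Taking differences gives $\dim Y_j=\dim X_j+\dim Z_j$.

\smallskip
{\it Step 4: $Y_0$ has type $k$.}
If $k$ is odd, then $Y_0=0$ by Step 3. If $k$ is even, then (\ref{sums}) and Steps 2 and 3 give
$$\sum_j\sig Y_j=\sig X_K+\sig Z_K=\sum_je_j\dim Y_j.$$
The terms with $j\ge1$ agree by iii), so $\sig Y_0=e_0\dim Y_0$.
\end{proof}

\subsection{Translation Functors and Jantzen's Determinant Formula}
Fix a simple reflection $s=s_\alpha$ of $W_\lambda$. Choose $\lambda'\in\lambda+\Lambda$ with $(\lambda',\alpha^\vee)=0$ and with $(\lambda',\beta^\vee)<0$ for the other positive roots $\beta$ of $\Delta_\lambda$. Let $d$ be the number of root hyperplanes which strictly separate $\lambda$ from $\lambda'$. It is zero if $\lambda$ is integral.

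Let $F$ be the finite-dimensional simple module with extremal weight $\lambda'-\lambda$. Let $TN$ be the component of $N\otimes F$ with the central character of $M(\lambda')$, and let $T'N$ be the component of $N\otimes F^*$ with that of $M(\lambda)$. We give them the forms induced by the product forms, and put
$$\theta N=(T'TN)\{(-1)^d\}.$$
These functors are exact and also apply to deformed modules. They commute with taking layers: this is clear for the tensor product from orthogonal bases, and we have already noted it for the projection.

We use two classical facts. The first is \cite[Satz 2.9]{J79}, \cite[7.5]{H}:
\begin{equation}\label{weights}
z\lambda'-x\lambda\ \text{ is a weight of $F$ if and only if }\ z\in\{x,xs\}.
\end{equation}
The weight in question is then $x(\lambda'-\lambda)$, which is extremal. The second is the case of an extremal weight in Jantzen's determinant formula.

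\begin{theorem}[{\cite[Section 5]{J74}}]\label{jantzen}
Let $v$ be the generator of $M(\mu)_A$. Let $e$ be a vector of norm $1$ and of extremal weight $\mu'-\mu$ in a finite-dimensional simple module $E$. Over $K$, the module $M(\mu)_A\otimes E$ is an orthogonal sum of Verma modules. The component of $v\otimes e$ in the summand of highest weight $\mu'+t\delta-\rho$ has norm
$$c(\mu,\mu')=\prod_{\beta\in\Delta^+,\ (\mu'-\mu,\beta^\vee)<0}\frac{(\mu'+t\delta,\beta^\vee)}{(\mu+t\delta,\beta^\vee)}.$$
\end{theorem}

Jantzen's formula is an identity of rational functions of the highest weight. We may evaluate it at $\mu+t\delta$ because the decomposition is regular wherever no coroot takes an integer value.

\begin{proposition}\label{trans}
Let $xs>x$ and $Y=\theta M(x\lambda)_A$. There is an orthogonal decomposition of modules $Y_K=X_K\oplus Z_K$, with projection $\pi$ onto $Z_K$, such that $X=Y\cap X_K$ and $Z=\pi(Y)$ satisfy $tZ\subset Y$ and
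\begin{align*}
TM(x\lambda)_A&\cong M(x\lambda')_A\{c_1\},&X&\cong M(xs\lambda)_A\{c_3\},\\
TM(xs\lambda)_A&\cong M(x\lambda')_A\{c_2\},&Z&\cong M(x\lambda)_A\{c_4\}.
\end{align*}
The scalars $c_1,c_2,c_3,c_4$ have valuations $0,1,0,-1$. If $\delta$ is dominant, then
\begin{align*}
\omega(c_1)&=n(x\lambda)-n(x\lambda')+d,&\omega(c_3)&=n(x\lambda)-n(xs\lambda)+1,\\
\omega(c_2)&=n(xs\lambda)-n(x\lambda')+d,&\omega(c_4)&=1.
\end{align*}
For general regular $\delta$, the signs of $c_1$ and $c_3$ are the same, and those of $c_2$ and $c_4$ are multiplied by $\sgn(\delta,x\alpha^\vee)$.
\end{proposition}

\begin{proof}
The module $M(\mu)_A\otimes E$ has a filtration with subquotients $M(\mu+\nu)_A$, where $\nu$ runs through the weights of $E$ with multiplicity. The subquotients are generated by the images of the vectors $v\otimes e$ with $e$ of weight $\nu$, and higher weights come first. By (\ref{weights}), only $M(x\lambda')_A$ survives in $TM(x\lambda)_A$ and in $TM(xs\lambda)_A$. In $T'M(x\lambda')_A$ there survive only a submodule $M(xs\lambda)_A$ and the quotient $M(x\lambda)_A$.

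The Casimir element acts on these last two by scalars whose difference is
$$|xs\lambda+t\delta|^2-|x\lambda+t\delta|^2=2t\,(xs\lambda-x\lambda,\delta),$$
a non-zero real multiple of $t$. Its eigenspaces give the decomposition of $Y_K$. Moreover $t\pi$ is an $A$-linear combination of the Casimir element and the identity, so $tZ\subset Y$. The four modules are thus Verma modules, and Theorem \ref{jantzen} gives the norms of their generators:
\begin{align*}
c_1&=c(x\lambda,x\lambda'),&c_3&=(-1)^dc_1\,c(x\lambda',xs\lambda),\\
c_2&=c(xs\lambda,x\lambda'),&c_4&=(-1)^dc_1\,c(x\lambda',x\lambda).
\end{align*}

The only positive root vanishing on $x\lambda'$ is $x\alpha$, and $(x\lambda,x\alpha^\vee)<0<(xs\lambda,x\alpha^\vee)$. So $t(\delta,x\alpha^\vee)$ occurs once in the numerator of $c_2$ and once in the denominator of $c_4$. All other factors are units whose signs do not depend on $\delta$.

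Now let $\delta$ be dominant. The contributions of a positive root $\beta$ to $\omega(c(\mu,\mu'))$ and to $n(\mu')-n(\mu)$ depend only on the signs of $(\mu,\beta^\vee)$ and $(\mu',\beta^\vee)$:
$$\begin{array}{c|ccccccc}
\text{signs}&\text{equal}&(+,-)&(-,+)&(+,0)&(-,0)&(0,+)&(0,-)\\\hline
\omega(c(\mu,\mu'))&0&2&0&1&0&0&1\\
n(\mu')-n(\mu)&0&-1&1&-1&0&1&0\\\hline
\text{sum}&0&1&1&0&0&1&1
\end{array}$$
In each of our four cases, exactly $d$ positive roots have signs $(+,-)$ or $(-,+)$. Hence $\omega(c(\mu,\mu'))+n(\mu')-n(\mu)$ equals $d$ when $\mu'=x\lambda'$, and equals $d+1$ when $\mu=x\lambda'$. The stated values follow.
\end{proof}

Taking layers in the proposition, we find for $xs>x$ that
\begin{equation}\label{TL}
TL(x\lambda)\cong L(x\lambda')\{[c_1]_0\},\qquad TL(xs\lambda)=0,
\end{equation}
and, with the convention $M(x\lambda)_{-1}=0$, that
\begin{equation}\label{TM}
T\big(M(xs\lambda)_j\big)\cong T\big(M(x\lambda)_{j-1}\big)\{[c_2/c_1]_1\}.
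\end{equation}
The modules $L(x\lambda')$ with $xs>x$ are pairwise non-isomorphic. By (\ref{TL}), $T$ takes modules of type $k$ in $\cO_\lambda$ to modules of type $k+d$.

\subsection{The Induction}

\begin{theorem}\label{positivity}
Let $\delta$ be dominant. The following hold for every $x\in W_\lambda$.
\begin{itemize}
\item[(A$_x$)] The layer $M(x\lambda)_j$ has type $n(x\lambda)-j$ for all $j$. In particular it is semisimple.
\item[(B$_x$)] If $s$ is a simple reflection with $xs>x$ and $ys<y$, then $(\theta L(x\lambda))[y]$ has type $n(x\lambda)-n(y\lambda)+1$.
\end{itemize}
\end{theorem}

\begin{proof}
Statement (A$_1$) holds because $M(\lambda)$ is simple. We use induction on the weight $x\lambda$. It is enough to fix $s$ with $xs>x$, to assume (A$_x$) and all (B$_z$) with $z\lambda<x\lambda$, and to deduce (B$_x$) for this $s$ together with (A$_{xs}$). Take $X,Y,Z$ from Proposition \ref{trans}.

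{\it The case $ys<y$.} Put $k=n(x\lambda)-n(y\lambda)+1$. We apply Lemma \ref{key} to $Y[y]$. Since $[y]$ is an exact functor, the corresponding sublattice and projection are $X[y]$ and $Z[y]$, and $tZ[y]\subset Y[y]$. We check the other hypotheses.

i) We have $Z[y]=M(x\lambda)_A[y]\{c_4\}$. As $y\ne x$, the layer $M(x\lambda)_0[y]$ is zero, so the form on $Z[y]$ is $A$-valued. It has type $k$ by (A$_x$), Lemma \ref{types} and $\omega(c_4)=1$.

ii) The layer $X[y]_0$ is $L(xs\lambda)[y]\{[c_3]_0\}$. It is zero unless $y=xs$, and then it has type $\omega(c_3)=k$.

iii) Let $j\ge1$. We have $Y[y]_j=\big(\theta(M(x\lambda)_j)\big)[y]$. By (A$_x$), the module $M(x\lambda)_j$ is an orthogonal sum of modules $L(z\lambda)\{c\}$ with $z\lambda<x\lambda$ and $n(z\lambda)+\omega(c)=n(x\lambda)-j$. Such a summand is killed by $\theta$ if $zs<z$. Otherwise (B$_z$) shows that it contributes a space of type $n(z\lambda)-n(y\lambda)+1+\omega(c)=k-j$.

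The lemma therefore applies. It says first that $Y[y]_0=(\theta L(x\lambda))[y]$ has type $k$, which is (B$_x$). It says next that $X[y]$ has type $k$, so $M(xs\lambda)_A[y]$ has type $k-\omega(c_3)=n(xs\lambda)-n(y\lambda)$. By Lemma \ref{types} ii), each submodule of $M(xs\lambda)_j$ isomorphic to $L(y\lambda)$ has type $n(xs\lambda)-j$.

{\it The case $ys>y$.} Let $L\subset M(xs\lambda)_j$ be isomorphic to $L(y\lambda)$. By (\ref{TL}), $TL$ is a simple submodule of $T(M(xs\lambda)_j)$. By (\ref{TM}) and (A$_x$), the latter module has type
$$(n(x\lambda)-j+1)+d+(\omega(c_2/c_1)-1)=n(xs\lambda)-j+d.$$
By Lemma \ref{types} i), the form on $TL$ is non-zero and of this type. Hence the form on $L$ is non-zero and of type $n(xs\lambda)-j$.

The two cases and Lemma \ref{types} i) prove (A$_{xs}$).
\end{proof}

\begin{corollary}\label{mult}
Let $\delta$ be dominant. Then $[M(x\lambda)_j:L(y\lambda)]$ is the coefficient of $q^{(\ell(x)-\ell(y)-j)/2}$ in $Q_{x,y}$. If $xs>x$ and $ys<y$, then
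$$[\theta L(x\lambda):L(y\lambda)]=\mathbf 1_{y=xs}+\mu_{x,y}.$$
\end{corollary}

\begin{proof}
Put $m_{x,y}=\sum_j[M(x\lambda)_j:L(y\lambda)]\,v^j$, and let $m'_{x,y}$ be the coefficient of $v$ in it. Let $xs>x$. If $ys>y$, then (\ref{TL}) and (\ref{TM}) give $m_{xs,y}=v\,m_{x,y}$.

If $ys<y$, then the dimension formula of Lemma \ref{key}, applied as in the proof above, reads
$$m_{xs,y}+v^{-1}m_{x,y}=\sum_{z<zs}m_{x,z}\,[\theta L(z\lambda):L(y\lambda)].$$
Its constant term says that $[\theta L(x\lambda):L(y\lambda)]=\mathbf 1_{y=xs}+m'_{x,y}$. Substituting this back, with $z$ in place of $x$, we get
$$m_{xs,y}+v^{-1}m_{x,y}=m_{x,ys}+\sum_{z<zs}m'_{z,y}\,m_{x,z}.$$
These two recursions and $m_{1,y}=\mathbf 1_{y=1}$ determine all the $m_{x,y}$, by induction on $x\lambda$. They are the classical rules a) and b), written for the polynomials $v^{\ell(x)-\ell(y)}Q_{x,y}(v^{-2})$.
\end{proof}

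\subsection{The Recursive Formulas}
The product of all positive coroots transforms under $x$ by $\det x=(-1)^{\ell(x)}$. Hence
$$o(x)=\tfrac12\big(n(x\lambda)-n(\lambda)-\ell(x)\big)$$
is an integer. It is zero if $\lambda$ is integral. Put
$$h(x,y)=(-1)^{o(x)-o(y)},\qquad g(x,y)=(-1)^{\varepsilon(x\lambda-y\lambda)}h(x,y).$$
These signs are symmetric, and $g(x,y)g(y,z)=g(x,z)$.

\begin{theorem}\label{main}
If $\delta$ is dominant, then
\begin{gather}
S^\delta_{x,y}(q)=g(x,y)\,P_{w_\lambda x,w_\lambda y}(-q),\label{closed}\\
ch_sL(x\lambda)=\sum_{y\le x}(-1)^{\ell(x)-\ell(y)}g(x,y)\,P_{y,x}(-1)\,R^\delta(y\lambda).\label{inverse}
\end{gather}
Now let $\delta$ be any regular direction, let $s=s_\alpha$ be a simple reflection of $W_\lambda$, and put $\eta=\sgn(\delta,x\alpha^\vee)$.
\begin{itemize}
\item[a)] If $xs>x$ and $ys>y$, then $S^\delta_{xs,y}=\eta\,g(x,xs)\,S^\delta_{x,y}$.
\item[a$'$)] If $sx>x$, $sy>y$ and $\delta$ is dominant, then $S^\delta_{sx,y}=g(x,sx)\,S^\delta_{x,y}$.
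\item[b)] If $xs>x$ and $ys<y$, then the equation
\begin{multline*}
-g(x,xs)\,S^\delta_{xs,y}(q)+\eta\,q\,S^\delta_{x,y}(q)\\
=\sum_{z<zs}a^\rho_{z,y,1}\,q^{(\ell(z)-\ell(y)+1)/2}S^\delta_{x,z}(q)-g(y,ys)\,S^\delta_{x,ys}(q)
\end{multline*}
holds identically in $q$ if $\delta$ is dominant, and holds at $q=1$ for every $\delta$. Here $a^\rho_{z,y,1}=g(z,y)(-1)^{(\ell(z)-\ell(y)-1)/2}\mu_{z,y}$ is the coefficient (\ref{adef}) for a dominant direction.
\end{itemize}
Starting from $S^\delta_{1,y}=\mathbf 1_{y=1}$, these rules determine the polynomials for dominant $\delta$, and the coefficients in Theorem \ref{chain} for every regular $\delta$.
\end{theorem}

\begin{proof}
Let $\delta$ be dominant. By Theorem \ref{positivity}, the space $M(x\lambda)_j[y]$ is zero or is definite of sign
$$(-1)^{(n(x\lambda)-n(y\lambda)-j)/2}=h(x,y)\,(-1)^{(\ell(x)-\ell(y)-j)/2}.$$
Corollary \ref{mult} gives its dimension, and (\ref{closed}) follows from (\ref{adef}). Inverting (\ref{RS}) gives (\ref{inverse}). Replacing $q$ by $-q$ in the classical rules gives a), a$'$) and b).

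Now let $\delta$ be regular and $xs>x$. By Proposition \ref{trans},
$$\sgn(c_2/c_1)=\eta\,h(x,xs),\qquad\sgn c_3=h(x,xs),\qquad\sgn c_4=-\eta.$$
Take $\sch$ of both sides of (\ref{TM}) and expand by Lemma \ref{witt}. The characters $\sch TL(y\lambda)$ with $ys>y$ are linearly independent, so
$$\sig M(xs\lambda)_j[y]=\eta\,h(x,xs)\sig M(x\lambda)_{j-1}[y]$$
for these $y$. This is a).

For b), let $ys<y$ and put $p_{x,y}=\sum_j\sig M(x\lambda)_j[y]$. We compute the coefficient of $\sch L(y\lambda)$ in $\sum_j\sch Y_j$ in two ways, using (\ref{sums}) and Lemma \ref{witt}. From $Y_K=X_K\oplus Z_K$ and from $Y_j=\theta(M(x\lambda)_j)$ we obtain
$$h(x,xs)\,p_{xs,y}-\eta\,p_{x,y}=\sum_{z<zs}p_{x,z}\,\sig\big((\theta L(z\lambda))[y]\big).$$
The form on $\theta L(z\lambda)$ does not involve $\delta$. So (B$_z$) and Corollary \ref{mult} give
$$\sig\big((\theta L(z\lambda))[y]\big)=h(z,y)\,(-1)^{(\ell(z)-\ell(y)+1)/2}\big(\mathbf 1_{y=zs}+\mu_{z,y}\big).$$
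Substituting this and multiplying by $-(-1)^{\varepsilon(x\lambda-y\lambda)}$ gives b) at $q=1$.
\end{proof}

\begin{remark}
For integral $\lambda$ we have $g(x,xs)=(-1)^{\varepsilon((\lambda,\alpha^\vee)x\alpha)}$. For dominant $\delta$, the three rules are then exactly those of \cite[Theorem 4.6.10]{Y08} as corrected and simplified in \cite{Y14}. For other chambers, Yee's rule b) has $\sgn(\delta,z\alpha^\vee)\,a^\delta_{z,y,1}$ where we have $a^\rho_{z,y,1}$.
\end{remark}

\section{Two Examples}\label{examples}
In both examples $\g_0=\mathfrak{su}(3)$, so $\varepsilon=0$. Let $\alpha_1,\alpha_2$ be the simple roots.

\subsection*{Example 1: A non-integral weight}
Let $\lambda=-\rho/2$ and $\delta=\rho$. Then $W_\lambda=\{1,s\}$, where $s$ is the reflection in $\alpha_1+\alpha_2$. We have $n(\lambda)=0$ and $n(s\lambda)=3$, so $o(s)=1$. Theorem \ref{main} gives $S^\rho_{s,1}=-1$.

To check this, let $v$ be the generator of $M(s\lambda)_A$. Both simple coroots take the value $p=t-\frac12$ on its weight. The vectors $Y_{\alpha_1}Y_{\alpha_2}v$ and $Y_{\alpha_2}Y_{\alpha_1}v$ have Gram matrix
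$$\begin{pmatrix}p(p+1)&p^2\\p^2&p(p+1)\end{pmatrix}.$$
At $t=0$ their sum is the singular vector generating $L(\lambda)$. Its norm is $2p(2p+1)=-2t+4t^2$, which is negative. So the factor $h(x,y)$, which does not appear in \cite{Y14}, cannot be omitted.

\subsection*{Example 2: An arbitrary direction}
Let $\lambda$ be integral, so that $g=1$. Let $\eta_1,\eta_2,\eta_3$ be the signs of $\delta$ on $\alpha_1,\alpha_2,\alpha_1+\alpha_2$. Rule a) gives
$$S^\delta_{s_1s_2,1}=\eta_1\eta_3,\qquad S^\delta_{s_2s_1,1}=\eta_2\eta_3,\qquad S^\delta_{s_2s_1,s_2}=\eta_3.$$
Rule b) with $x=s_2s_1$ and $y=s=s_2$ then gives
$$S^\delta_{w_\lambda,s_2}(1)=\eta_1\eta_3+\eta_2\eta_3-1=\eta_1\eta_2.$$

Compare this with \cite[Theorem 4.6.10]{Y08} for a general chamber. Up to signs independent of $\delta$, rule a) there gives $S^\delta_{s_1s_2,1}=\eta_1\eta_3$, while rule a$'$) gives $S^\delta_{s_1s_2,1}=\eta_1\eta_2$. These cannot agree in all chambers. Rule b), even as amended in \cite{Y14}, gives $S^\delta_{w_\lambda,s_2}=S^\delta_{s_2s_1,1}=\eta_2\eta_3$, which is wrong when $\eta_1\ne\eta_3$. Thus both a$'$) and b) must be restricted or changed outside the dominant chamber, as they are in Theorem \ref{main}.

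\end{document}
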